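# The sinh-Gordon model on the cylinder at large and small radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the massless sinh-Gordon model on a cylinder of radius $R$, for every coupling $\gamma\in(0,2)$. As $R\to\infty$, the spectral gap converges to a positive mass and the vertex correlations converge exponentially fast. We also find the exact exponential order of the finite-size correction to the ground state energy. A mass gap uniform in the volume was previously known only for $\gamma<\sqrt2$. As $R\to0$, we prove the reflection quantization condition predicted by Zamolodchikov and Zamolodchikov. It gives the whole spectrum in any bounded window, with multiplicities, up to an error that is a positive power of $R$.

## 1. Introduction

### 1.1 The model

Fix $\gamma\in(0,2)$ and put $Q=\frac\gamma2+\frac2\gamma$. Let $\varphi$ be the mean-zero Gaussian free field on the unit circle, and let $\mathcal F$ be the $L^2$ space of its law. Let $\varphi_t$ be the Ornstein–Uhlenbeck process whose $n$-th Fourier mode relaxes at rate $|n|$, and write $-\mathbf P$ for its generator. Then $\mathcal F=\bigoplus_{N\ge0}\mathcal F_N$, where $\mathbf P=N$ on the finite-dimensional space $\mathcal F_N$. Put $\mathcal H=L^2(\mathbb R,dc;\mathcal F)$ and $H^0=-\frac12\partial_c^2+\mathbf P$.

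Guillarmou, Gunaratnam and Vargas [GGV] define the sinh-Gordon Hamiltonian by
$$e^{-tH_\mu}u(c,\varphi)=\mathbb E_\varphi\Big[u(c+B_t,\varphi_t)\exp\big(-\mu e^{\gamma c}M_t^+-\mu e^{-\gamma c}M_t^-\big)\Big].\tag{1}$$
Here $B$ is an independent Brownian motion. The variable $M_t^\pm$ is the mass, over the time interval $[0,t]$, of the Gaussian multiplicative chaos $\lim\varepsilon^{\gamma^2/2}e^{\pm\gamma(B+\varphi^\varepsilon)}$, where $\varphi^\varepsilon$ is the circle average. It has finite mean and all negative moments.

They prove that $e^{-tH_\mu}$ is self-adjoint and Hilbert–Schmidt. The eigenvalues of $H_\mu$ satisfy $0<\lambda_0(\mu)<\lambda_1(\mu)\le\cdots$, and the ground state $\psi_0$ is positive. Their measure $\langle\cdot\rangle_{\mathcal C_R}$ on fields $\phi$ on $\mathcal C_R=\mathbb R\times(\mathbb R/2\pi R\mathbb Z)$ is obtained as follows. Put
$$\mu_R=\mu R^{\gamma Q},$$
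take the stationary Markov process given by the ground state transform of $H_{\mu_R}$, and dilate it by $R$.

An *observable* is an expression
$$F=e^{\phi(f)}\prod_{i=1}^kV_{\alpha_i}(z_i),\qquad |\alpha_i|<Q,$$
where $k\ge0$, the points $z_i\in\mathbb R^2$ are distinct, and $f$ is real, bounded and compactly supported. Its expectation is defined by replacing $V_\alpha(z)$ with $\varepsilon^{\alpha^2/2}e^{\alpha\phi^\varepsilon(z)}$ and letting $\varepsilon\to0$.

### 1.2 Previous results

The results of [GGV] are for fixed $R$. That paper lists as open problems the asymptotics $\lambda_0(\mu_R)\sim cR^2$, the limit of the one-point function as $R\to\infty$, and Teschner's conjectural description of the spectrum [T]. The subsequent progress is as follows.

* Barashkov, Oikarinen and Wong [BOW] bounded the free energy per unit area on large tori between two positive constants.
* Abdelghani, Bauerschmidt, Hofstetter and Zeitouni [ABHZ] proved a mass gap for the *hierarchical* model, for all $\gamma<2$.
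* Abdelghani, Bauerschmidt, Bodineau and Dagallier [ABBD] treated the Euclidean model for $\gamma<\sqrt2$ (their $b^2<\frac12$). They proved a log-Sobolev inequality and exponential decay uniformly on tori, obtained subsequential periodic limits, and constructed a massive planar theory from zero boundary conditions. They left the range $\gamma\in[\sqrt2,2)$ open.

For $R\to0$ there are predictions in the physics literature [ZZ], [T, §5.2], but I know of no proof.

### 1.3 New results

**Theorem 1 (large radius).** *Let $\gamma\in(0,2)$ and $\mu>0$. There is $m\in(0,\infty)$ such that the following hold as $R\to\infty$.*

*(a) $R^{-1}\big(\lambda_1(\mu_R)-\lambda_0(\mu_R)\big)\to m$.*

*(b) Every observable has a limiting expectation $\langle F\rangle_\infty$, and for every $m'<m$,*
$$\langle F\rangle_{\mathcal C_R}=\langle F\rangle_\infty+O(e^{-2\pi m'R}).$$
*Moreover $\langle V_\alpha(0)\rangle_\infty>0$ for all $|\alpha|<Q$.*

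*(c) The map $f\mapsto\langle e^{\phi(f)}\rangle_\infty$ is the Laplace transform of a translation-invariant probability measure on $\mathcal S'(\mathbb R^2)$. Let $d$ be the sup-norm distance between the supports of $f$ and $g$. A bound*
$$|\langle\phi(f)\phi(g)\rangle_\infty|\le Ce^{-m'd}\|f\|_2\|g\|_2\tag{2}$$
*holds for every $m'<m$ and for no $m'>m$.*

*(d) The ground state energy satisfies*
$$\lambda_0(\mu_R)=2\pi\gamma Q\,\mu\,\langle V_\gamma(0)\rangle_\infty\,R^2+\frac1{12}-e^{-(2\pi m+o(1))R}.$$

The last term in (d) has the sign and exponent expected of a Lüscher correction.

The second theorem uses Liouville theory. Let $H^+$ be defined by (1) with $\mu=1$ and $M_t^-$ deleted. This is the Liouville Hamiltonian minus $Q^2/2$. Its reflection coefficient is
$$\mathcal R(p)=-\Big(\frac{\pi\Gamma(\gamma^2/4)}{\Gamma(1-\gamma^2/4)}\Big)^{-2ip/\gamma}\frac{\Gamma(1+i\gamma p/2)\,\Gamma(1+2ip/\gamma)}{\Gamma(1-i\gamma p/2)\,\Gamma(1-2ip/\gamma)}.$$
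For Young diagrams with $|\nu|+|\tilde\nu|=N$, let
$$q_{\nu,\tilde\nu}(p)=e^{-ipc}\,\mathbf L^0_{-\nu}\tilde{\mathbf L}^0_{-\tilde\nu}\,e^{ipc}\in\mathcal F_N$$
be the free-field Virasoro descendants, denoted $\mathcal Q_{Q+ip,\nu,\tilde\nu}$ in [BGKRV]. They are polynomial in $p$. For real $p$, their Gram matrix is a product of Shapovalov matrices with central charge $1+6Q^2$ and weight $(Q^2+p^2)/4$ [GKRV, §4]. It is even in $p$, and it is nondegenerate by Kac's determinant formula. Hence
$$S_N(p)\,q_{\nu,\tilde\nu}(p)=\mathcal R(p)\,q_{\nu,\tilde\nu}(-p)$$
defines an operator on $\mathcal F_N$ that is unitary for real $p$, analytic near $\mathbb R$, and satisfies $S_N(0)=-1$. We use two published facts.

**(L1)** [GKRV] The operator $H^+$ has no eigenvector in $\mathcal H$.

**(L2)** [BGKRV, Theorem 1.2] For $p>0$ and $v\in\mathcal F_N$, the equation $H^+\Psi=(N+p^2/2)\Psi$ has a weak solution such that $\Psi-e^{ipc}v-e^{-ipc}S_N(p)v$ is square integrable on $\{c<0\}$. For every $\beta>0$, the function $e^{\beta\min(c,0)}\Psi$ lies in the form domain of $H^+$.

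Put $\Pi v(\varphi)=v(-\varphi)$. By analytic perturbation theory for normal matrices [K, Ch. II], the unitary family $\Pi S_N(p)$ has a real-analytic orthonormal eigenbasis $e_{N,k}(p)$, $1\le k\le\dim\mathcal F_N$. Since $\Pi S_N(0)=-\Pi$, its eigenvalues have the form $\pm e^{i\vartheta_{N,k}(p)}$, with $\vartheta_{N,k}$ real analytic and $\vartheta_{N,k}(0)=0$.

**Theorem 2 (small radius).** *Let $\gamma\in(0,2)$ and $E>0$. There are $C,\delta>0$ such that the following holds for all small $\mu$. Put $L=\gamma^{-1}\log(1/\mu)$. Let $\Lambda_0\le\Lambda_1\le\cdots$ list, with multiplicity, the numbers $N+p^2/2\le E+1$, where $(N,k,p)$ runs over the solutions of*
$$2pL+\vartheta_{N,k}(p)\in\pi\mathbb Z,\qquad p>0.\tag{3}$$
*Then $|\lambda_j(\mu)-\Lambda_j|\le C\mu^\delta$ for every $j$ with $\Lambda_j\le E$.*

Applied to $\mu_R$, this describes the limit $R\to0$. For fixed $j$ only $N=0$ contributes, and then $e^{i\vartheta_{0,1}}=-\mathcal R$. Thus (3) gives $\lambda_j$ to all orders in $1/\log(1/\mu)$. The Taylor series of $\log\Gamma$ gives the first terms:
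$$\lambda_j(\mu)=\frac{\pi^2(j+1)^2}{8\mathcal L^2}-\frac{\pi^4\zeta(3)(j+1)^4}{48\mathcal L^5}\Big(\frac{\gamma^3}8+\frac8{\gamma^3}\Big)+O(\mathcal L^{-7}),$$
where $\gamma_E$ is Euler's constant and
$$\mathcal L=-\frac1\gamma\log\frac{\pi\mu\,\Gamma(\gamma^2/4)}{\Gamma(1-\gamma^2/4)}-\gamma_EQ.$$

I do not prove the conjectured closed formulas for $m$ and $\langle V_\alpha\rangle_\infty$, nor Teschner's exact equations at finite $R$.

**Methods.** Theorem 1 uses the finite-size criterion of Simon and Lieb [Si2, Li], the random walk representation [BFS1, BFS2], Simon's use of the FKG inequality to identify the gap, and Nelson's symmetry (see [Si1] for the last two). The idea of combining a Schwinger–Dyson identity with first-order perturbation theory at a single scale also appears in [ABBD]. Here that step needs only a moment of the chaos of some order greater than $1$, which is why it covers all $\gamma<2$. Theorem 2 is proved by gluing two Liouville scattering problems in exponentially weighted spaces. Its proof, in Section 4, is independent of Sections 2 and 3.

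## 2. Tori and lattices

Write $\ell=2\pi R$. Let $\Sigma=(\mathbb R/\ell'\mathbb Z)\times(\mathbb R/\ell\mathbb Z)$, with time as the first coordinate, and put $\tau=\ell'/\ell$. We write $\|x\|$ for Euclidean distance and $|x|$ for sup-norm distance to the origin.

Let $X$ be the mean-zero free field on $\Sigma$. Its covariance is $K(x-y)$, where $K(x)=-\log\|x\|+\kappa+o(1)$ as $x\to0$. Put $M^\pm=\lim\varepsilon^{\gamma^2/2}e^{\pm\gamma X^\varepsilon}dx$. Define the partition function $Z$ and the probability measure $\langle\cdot\rangle_{\ell,\ell'}$ by
$$Z(\ell,\ell')\langle F\rangle_{\ell,\ell'}=\frac1{2\pi\sqrt\tau\,\eta(i\tau)^2}\int_{\mathbb R}\mathbb E\Big[F(c+X)e^{-\mu e^{\gamma c}M^+(\Sigma)-\mu e^{-\gamma c}M^-(\Sigma)}\Big]dc,\tag{4}$$
where $\eta$ is Dedekind's function. Since $\eta(i/\tau)=\sqrt\tau\,\eta(i\tau)$, we have
$$Z(\ell,\ell')=Z(\ell',\ell).\tag{5}$$

For rational $\ell,\ell'$ we use the lattice $\Sigma_a=\Sigma\cap a\mathbb Z^2$, where $a\to0$ along the sequence $1/k!$. Let $\Delta$ be the unnormalized graph Laplacian. The potential kernel $\mathfrak a$ of $\mathbb Z^2$ satisfies $\Delta\mathfrak a=2\pi\delta_0$, $\mathfrak a(0)=0$ and $\mathfrak a(x)=\log\|x\|+c_0+o(1)$ at infinity [LL]. Put $\tilde a=ae^{-c_0}$. The lattice measure $\langle\cdot\rangle^a_{\ell,\ell'}$ has action
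$$\frac1{4\pi}\sum_{\text{edges }xy}(\phi_x-\phi_y)^2+2\mu\,\tilde a^{\gamma^2/2}a^2\sum_x\cosh\gamma\phi_x .$$
We extend lattice fields as constants on the cells centred at the sites, and put $V_\alpha(z)=\tilde a^{\alpha^2/2}e^{\alpha\phi(z)}$.

A *test functional* is an observable, a product $\phi(f)\phi(g)$, or a bounded Lipschitz function of finitely many $\phi(f_i)$. All test functions are bounded and compactly supported.

**Lemma 3.** *On a torus with rational sides, $\langle F\rangle^a_{\ell,\ell'}\to\langle F\rangle_{\ell,\ell'}$ for every test functional. On any torus containing its support, the expectation of an observable exists, is positive, and is continuous in $\ell$ at fixed $\tau$.*

*Proof.* Constants here may depend on the torus. Write $\phi=c+X^a$, where the mean-zero lattice free field $X^a$ is built from the same Gaussian Fourier coefficients as $X$. Let $K_a$ be its covariance. The Fourier series show that $K_a\to K$ in $L^2(\Sigma)$. They also show that $\mathbb E[\xi X^a(\cdot)]\to\mathbb E[\xi X(\cdot)]$ in $L^2(\Sigma)$ for every $\xi$ in the Gaussian space.

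The function
$$K_a(x)+\mathfrak a(x/a)+\log\tilde a-\frac{\pi\|x\|^2}{2\ell\ell'}$$
is discrete harmonic away from the nonzero periods, and it converges in $L^2_{\rm loc}$. By interior estimates, it converges uniformly on the fundamental domain centred at $0$. Hence $K_a\to K$ locally uniformly off $0$, and
$$K_a(x)=-\log(|x|\vee a)+O(1),\qquad K_a(0)=-\log\tilde a+\kappa+o(1).$$

Put $M_a^\pm=\tilde a^{\gamma^2/2}e^{\pm\gamma X^a}dx$. Kahane's convexity inequality transfers the standard moment bounds for circle averages [BP, Ch. 3] to $M_a^\pm$. Uniformly in $a$, the mass of a fixed disc has bounded moments of every order $q\in(-\infty,4/\gamma^2)$. For discs $\mathbb D_r$ of radius $r\in[a,1]$ and $q\in(0,1)$,
$$\mathbb E[M_a^\pm(\mathbb D_r)^q]\le Cr^{\gamma Qq-\gamma^2q^2/2}.\tag{6}$$
In particular the total masses are uniformly integrable. By Shamov's approximation theorem [Sh, Theorem 25], uniform integrability and the two convergences in the first paragraph imply that $\int g\,dM_a^\pm\to\int g\,dM^\pm$ in $L^1$ for bounded $g$.

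Now let $F$ be an observable. Girsanov's theorem replaces $F$ by $C_ae^{c(\int f+\sum\alpha_i)}$, where $C_a$ has a positive limit. It replaces $M_a^\pm$ by $e^{\pm\gamma h_a}M_a^\pm$, where
$$h_a=K_a*f+\sum_i\alpha_iK_a(\cdot-z_i).$$
The functions $h_a$ converge locally uniformly off the $z_i$. By (6) and a dyadic decomposition, the new mass within distance $r$ of $z_i$ has $q$-th moment at most
$$Cr^{q\gamma(Q-|\alpha_i|)-\gamma^2q^2/2},$$
provided $q$ is small enough that the exponent is positive. So the new total masses converge in probability to finite limits.

The inequality $e^{-y}\le C_qy^{-q}$ and the negative moments bound the $c$-integrand by $Ce^{-|c|}$. Dominated convergence gives a positive limit. The same argument applies to circle averages and gives the same limit. It also gives continuity in $\ell$, because after rescaling to a fixed torus only $\mu$, the $z_i$ and the dilation of $f$ vary. The other test functionals need only the dominated convergence step. ∎

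Put $\mathsf H_\ell=R^{-1}(H_{\mu_R}-\frac1{12})$. Let $E_j(\ell)$ be its eigenvalues and $m_\ell=E_1(\ell)-E_0(\ell)$ its gap. These are continuous in $\ell$, since the kernel of $e^{-H_\mu}$ is continuous in $\mu$ in $L^2$ by dominated convergence.

**Lemma 4.** *We have $Z(\ell,\ell')=\operatorname{Tr}e^{-\ell'\mathsf H_\ell}$. For every test functional, $\langle F\rangle_{\ell,\ell'}\to\langle F\rangle_{\mathcal C_R}$ as $\ell'\to\infty$.*

*Proof.* The kernel of $e^{-tH_\mu}$ is the free kernel times the bridge expectation of the weight in (1) [GGV, §3.3]. So the trace is the integral of that weight against the free loop measure.

For the zero mode, the loop measure is $(2\pi t)^{-1/2}dc$ times the law of a Brownian bridge. For each of the two coordinates of frequency $n$, it is $(1-e^{-nt})^{-1}$ times the Gaussian law with covariance $\sum_{k\in\mathbb Z}e^{-n|s-s'+kt|}$. After dilation by $R$, with $t=2\pi\tau$, these are the Fourier modes of $c+X$. Finally,
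$$e^{t/12}(2\pi t)^{-1/2}\prod_{n\ge1}(1-e^{-nt})^{-2}$$
is the prefactor in (4). This proves the trace formula.

Let $F$, regularized if necessary, be supported in the interior of a time interval of length $s$. Let $\mathcal B_F$ be the Feynman–Kac operator for $e^{-s\mathsf H_\ell}$ with $F$ inserted. In the same way,
$$\langle F\rangle_{\ell,\ell'}=\frac{\operatorname{Tr}(\mathcal B_Fe^{-(\ell'-s)\mathsf H_\ell})}{\operatorname{Tr}e^{-\ell'\mathsf H_\ell}}=e^{sE_0(\ell)}(\mathcal B_F\psi_0,\psi_0)+o(1)\|\mathcal B_F\|,$$
where $o(1)$ does not depend on $F$. The main term is $\langle F\rangle_{\mathcal C_R}$. If $F^*$ is the reflection of $F$ in an endpoint of the interval, then
$$\|\mathcal B_F\|_{\rm HS}^2\le Z(\ell,2s)\langle|FF^*|\rangle_{\ell,2s}.$$
By Lemma 3 this stays bounded as $\varepsilon\to0$. So the limits $\varepsilon\to0$ and $\ell'\to\infty$ commute. ∎

## 3. Proof of Theorem 1

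### 3.1 Correlation inequalities

Put $J=1/(2\pi)$. Our lattice measures have densities proportional to
$$\exp\Big(\sum_{\text{edges}}J_{xy}\phi_x\phi_y-\sum_xv_x(\phi_x^2)\Big),$$
with $J_{xy}=J$ and each $v_x$ convex and superlinear. Let $\langle\cdot\rangle_D$ be the measure with $\phi=0$ off $D$. For entire functions $F$ of exponential type with nonnegative Taylor coefficients, the following hold.

**(G)** (Griffiths; see [Si1, Ch. VIII].) The expectation $\langle F\rangle$ is nonnegative and increasing in the couplings. It decreases when the density is multiplied by positive nonincreasing functions of the individual $|\phi_x|$. In particular $\langle F\rangle_D\le\langle F\rangle$.

**(N)** (Gaussian inequality.) $\langle\phi_xF\rangle\le\sum_y\langle\phi_x\phi_y\rangle\langle\partial_yF\rangle$.

**(SL)** (Simon–Lieb.) For $x\in D$ and any $y$,
$$\langle\phi_x\phi_y\rangle\le\langle\phi_x\phi_y\rangle_D+J\sum_{z\in D,\ z'\notin D,\ z\sim z'}\langle\phi_x\phi_z\rangle_D\langle\phi_{z'}\phi_y\rangle .$$

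We recall why (N) and (SL) hold for this class. The random walk representation [BFS1, BFS2] states that
$$\langle\phi_xF\rangle=\sum_y\sum_{\omega:x\to y}J^{|\omega|}\int d\nu_\omega(t)\,\mathcal Z(t)\,\langle\partial_yF\rangle_t .$$
Here $\nu_\omega$ is the measure on local times obtained by giving each visit of the walk a Lebesgue-distributed duration. The measure $\langle\cdot\rangle_t$ has potentials $v_x(\phi_x^2+2t_x)$, and $\mathcal Z(t)$ is its partition function divided by the original one.

Convexity of $v_x$ and (G) give $\langle\partial_yF\rangle_t\le\langle\partial_yF\rangle$, which proves (N). They also give
$$\partial_{J_{zz'}}\log\mathcal Z(t)=\langle\phi_z\phi_{z'}\rangle_t-\langle\phi_z\phi_{z'}\rangle\le0 .$$
Switching off the couplings between $D$ and its complement therefore shows that $\mathcal Z(t)\le\mathcal Z_D(t)$ for $t$ supported in $D$. This bounds the contribution of walks that stay in $D$ by $\langle\phi_x\phi_y\rangle_D$. Split any other walk at its first step $zz'$ out of $D$, and let $t$ be the local time of the first part. The sum over the second part is
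$$\mathcal Z(t)\langle\phi_{z'}\phi_y\rangle_t\le\mathcal Z_D(t)\langle\phi_{z'}\phi_y\rangle .$$
This proves (SL).

We need two more facts. For real Lipschitz $F,G$, apply the FKG inequality to the increasing functions $\sum_x\|\partial_xF\|_\infty\phi_x\pm F$ and their analogues for $G$. This gives
$$|\operatorname{Cov}(F,G)|\le\sum_{x,y}\|\partial_xF\|_\infty\|\partial_yG\|_\infty\langle\phi_x\phi_y\rangle.\tag{7}$$
Next, allow an extra term $\frac s2\sum_{y\in A}\phi_y^2$ in the action, with $s\ge0$. For $h\ge0$ put $w(y)=\sum_xh_x\langle\phi_x\phi_y\rangle$. Integration by parts in $\phi_y$, together with $\langle\phi_x\sinh\gamma\phi_y\rangle\ge0$, gives
$$(-J\Delta+s1_A)w\le h\tag{8}$$
at every site where the field is not fixed to zero.

### 3.2 Exponential decay

For an integer $n\ge1$, let $D_n=(-n,n)^2\cap a\mathbb Z^2$ and $\langle\cdot\rangle_n=\langle\cdot\rangle_{D_n}$. Let $\bar\phi$ be the average of $\phi$ over $D_1$, and put
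$$w_n(z)=\langle\bar\phi\,\phi_z\rangle_n,\qquad \theta_n^a=J\sum_{z\in D_n,\ z'\notin D_n,\ z\sim z'}w_n(z),\qquad\theta_n=\limsup_{a\to0}\theta_n^a .$$

Call $m'\ge0$ *good* if there are $C,\ell_0$ such that, for all rational $\ell,\ell'\ge\ell_0$ and all small $a$,
$$a^2\sum_{x\in\Sigma_a}e^{m'|x|}\langle\phi_0\phi_x\rangle^a_{\ell,\ell'}\le C.\tag{9}$$
**We define $m$ as the supremum of the good numbers.** By Young's inequality and Lemmas 3 and 4, a good $m'$ gives the bound (2) uniformly on these tori and on the corresponding cylinders.

**Lemma 5.** *If $m'\ge0$ and $\theta_ne^{m'(n+1)}<1$ for some $n$, then $m'$ is good.*

*Proof.* Let $\ell,\ell'\ge4n$. Put $u(x)=\langle\phi_0\phi_x\rangle^a_{\ell,\ell'}$, and let $U<\infty$ be the left side of (9). Apply (SL) in $y+D_n$ and average the first point over $y+D_1$. This gives
$$\frac1{\#D_1}\sum_{x\in D_1}u(y+x)\le w_n(-y)+\sum_{|z'|=n}P(z')u(y+z'),$$
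where $P\ge0$ has total mass $\theta_n^a$. Multiply by $a^2e^{m'|y|}$ and sum over $y$:
$$e^{-m'}U\le e^{m'n}a^2\sum_zw_n(z)+\theta_n^ae^{m'n}U.$$
By (G), $w_n$ is at most its value at $\mu=0$, so $a^2\sum w_n\le Cn^2$. For small $a$, the last term can be absorbed into the left side. ∎

**Lemma 6.** *Let $f_\pm$ be the indicator function of $\pm[\frac14,\frac12]^2$. If $\mu$ is small enough, then $\theta_1<1$ and $\liminf_{a\to0}\langle\phi(f_-)\phi(f_+)\rangle_1>0$.*

*Proof.* Put $Y^\pm=\tilde a^{\gamma^2/2}a^2\sum_{x\in D_1}e^{\pm\gamma\phi_x}$. Integration by parts along the constant vector on $D_1$ gives
$$1=\theta_1^a+\mu\gamma\,\langle\bar\phi\,(Y^+-Y^-)\rangle_1.\tag{10}$$
Let $\mathbb E$ denote the Gaussian measure obtained at $\mu=0$, and let $G_a$ be its covariance. The standard Green function estimates [LL] give $0\le G_a(x,y)\le-\log(|x-y|\vee a)+C$. On $[-\frac12,\frac12]^2$ they give $G_a\ge c>0$ and $G_a(x,x)\ge-\log a-C$. Hence $\mathbb E[\phi(f_-)\phi(f_+)]\ge c$ and
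$$\mathbb E[\bar\phi(Y^+-Y^-)]=2\gamma\,\tilde a^{\gamma^2/2}a^2\sum_x\mathbb E[\bar\phi\phi_x]\,e^{\gamma^2G_a(x,x)/2}\ge c,$$
uniformly in small $a$.

Fix $q\in(1,4/\gamma^2)$. By Kahane's inequality, $Y^\pm$ is bounded in $L^q$ uniformly in $a$. The Gaussian variables $\bar\phi$ and $\phi(f_\pm)$ have bounded variance. For every $r\in[1,\infty)$,
$$\|1-e^{-\mu(Y^++Y^-)}\|_{L^r}\le(C\mu)^{1/r}.$$
By Hölder's inequality, both interacting expectations therefore tend to their Gaussian values as $\mu\to0$, uniformly in $a$. Together with (10), this proves the lemma. ∎

The substitution $(R,\mu)\mapsto(sR,s^{-\gamma Q}\mu)$ only dilates the model. So it suffices to prove Theorem 1 for one value of $\mu$, and we fix one as in Lemma 6. Lemmas 5 and 6 give $m>0$.

**Lemma 7.** *Let $0<\bar m<\infty$. Suppose that, with one constant $C$,*
$$\limsup_{a\to0}\langle\phi(f)\phi(g)\rangle_n\le Ce^{-\bar md}\|f\|_2\|g\|_2$$
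*for all $n$ and all $f,g\ge0$ whose supports are separated by a time $d$. Then $\bar m\le m$.*

*Proof.* Let $n>4$. The function $w_n$ is subharmonic off $D_1$. Inside $D_n$ this is (8), and outside it follows from $w_n\ge0$.

Choose a smooth $\chi\ge0$ that equals $0$ for $|z|\le n-1$ and $1$ for $|z|\ge n$, with second derivatives bounded independently of $n$. Then
$$\theta_n^a=J\sum_{z\notin D_n}\Delta w_n(z)\le J\sum\chi\,\Delta w_n=J\sum w_n\,\Delta\chi\le Ca^2\sum_{|z|\ge n-2}w_n(z).$$
By the symmetries of the square, the right side is at most $C\langle\phi(f)\phi(g)\rangle_n$, where $f=1_{[-1,1]^2}$ and $g=1_{[n-3,n]\times[-n,n]}$. Thus $\theta_n\le C\sqrt n\,e^{-\bar m(n-4)}$. By Lemma 5, every $m'\in[0,\bar m)$ is good. ∎

### 3.3 The gap: proof of (a)

Let $m'$ be good and let $\ell\ge\ell_0$ be rational. Let $F$ be a real bounded Lipschitz function of finitely many $\phi(f_i)$, with the $f_i$ supported in times $[0,1]$. Let $F^*$ be its reflection in time $0$, and $F_t$ its translate by time $t$. By (7), (9) and Lemmas 3 and 4,
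$$\operatorname{Cov}_{\mathcal C_R}(F^*,F_t)=O(e^{-m't}).$$

Let $\xi_F$ be the conditional expectation of $F$ given the time-zero field, and let $\psi_j$ be the eigenfunctions of $\mathsf H_\ell$. The Markov property and reversibility give
$$\operatorname{Cov}_{\mathcal C_R}(F^*,F_t)=\sum_{j\ge1}e^{-t(E_j(\ell)-E_0(\ell))}|(\xi_F\psi_0,\psi_j)|^2 .$$
Since the paths are continuous, such $F$ approximate every real square-integrable function of the time-zero field. As $\psi_0>0$, some $\xi_F\psi_0$ is not orthogonal to $\psi_1$. Hence $m_\ell\ge m'$. By continuity in $\ell$, we conclude that $\liminf_{\ell\to\infty}m_\ell\ge m$.

Conversely, let $f,g\ge0$ have supports separated by a time $d$. The field has mean zero, so for large rational $\ell$,
$$\limsup_{a\to0}\langle\phi(f)\phi(g)\rangle_n\le\langle\phi(f)\phi(g)\rangle_{\mathcal C_R}\le e^{-m_\ell d}\langle\phi(f)^2\rangle^{1/2}_{\mathcal C_R}\langle\phi(g)^2\rangle^{1/2}_{\mathcal C_R}\le Ce^{-m_\ell d}\|f\|_2\|g\|_2 .$$
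The three steps use (G), the spectral gap and (9), in that order. Taking $f_\pm$ from Lemma 6 shows that $\bar m=\limsup m_\ell$ is finite. Lemma 7 then gives $\bar m\le m$. So $m_\ell\to m\in(0,\infty)$. ∎

### 3.4 The infinite-volume limit: proof of (b) and (c)

Let $F$ be an observable supported in $(-r,r)^2$. Let $\bar F$ be obtained from it by replacing $f$ and the $\alpha_i$ with their absolute values. On the lattice, $\bar F$ is a constant times $\exp\sum_xh_x\phi_x$, where $h\ge0$ and $\sum h_x\le C$.

Fix a good $m'$, a large integer $n$, and a rational torus with sides at least $2n+2$. Put $A=\Sigma_a\setminus D_n$. Adding $\frac s2\sum_A\phi_y^2$ to the action gives measures $\langle\cdot\rangle^{(s)}$. They interpolate between the torus measure at $s=0$ and $\langle\cdot\rangle_n$ at $s=\infty$.

Put $u_s(y)=\sum_xh_x\langle\phi_x\phi_y\rangle^{(s)}$. Two applications of (N) give
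$$\langle\phi_y^2\bar F\rangle^{(s)}\le\big(\langle\phi_y^2\rangle^{(s)}+u_s(y)^2\big)\langle\bar F\rangle^{(s)} .$$
Together with (G), this yields
$$0\le-\partial_s\log\langle\bar F\rangle^{(s)}\le\tfrac12\sum_{y\in A}u_s(y)^2.\tag{11}$$

By (8), $u_0$ is subharmonic off the support of $h$. For $|y|=n-1$, (G), the discrete mean value inequality and (9) give
$$u_s(y)\le u_0(y)\le Ca^2\sum_{|y'-y|\le1}u_0(y')\le Ce^{-m'n}.$$

Let $k_s$ minimize
$$\mathcal E_s(k)=J\sum_{\rm edges}(k_x-k_y)^2+s\sum_Ak_y^2$$
subject to $k=1$ on $\{|y|\le n-1\}$. Off that set, $(-J\Delta+s1_A)k_s=0$. So (8) and the maximum principle give $u_s\le Ce^{-m'n}k_s$ on $A$.

We have $\frac d{ds}\mathcal E_s(k_s)=\sum_Ak_s^2$. The trial function $\min(1,(n-|y|)_+)$ shows that $\mathcal E_s(k_s)\le Cn$ for all $s$. Integrating (11) over $s\in(0,\infty)$ therefore gives
$$0\le\log\langle\bar F\rangle^a_{\ell,\ell'}-\log\langle\bar F\rangle_n\le Cne^{-2m'n}.\tag{12}$$
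The Taylor coefficients of $\bar F$ dominate those of $F$ in absolute value. Applying (G) to each monomial gives
$$|\langle F\rangle^a_{\ell,\ell'}-\langle F\rangle_n|\le\langle\bar F\rangle^a_{\ell,\ell'}-\langle\bar F\rangle_n\le Cne^{-2m'n}\langle\bar F\rangle^a_{\ell,\ell'}.\tag{13}$$

The measure $\langle\cdot\rangle_n$ does not depend on the torus. Compare two tori through it, with $n$ as large as both allow, and let $a\to0$. By (12) and Lemma 3, $\langle\bar F\rangle_{\ell,\ell'}$ has a finite positive limit as $\ell,\ell'\to\infty$. By (13), $\langle F\rangle_{\ell,\ell'}$ also has a limit, and for every $m'<m$,
$$|\langle F\rangle_{\ell,\ell'}-\langle F\rangle_\infty|\le Ce^{-m'\min(\ell,\ell')}.\tag{14}$$
By continuity, (14) holds for all large $\ell,\ell'$ with rational ratio. Letting $\ell'\to\infty$ proves the estimate in (b). Positivity follows from $\langle V_\alpha\rangle=\langle V_{|\alpha|}\rangle$.

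For (c), inequality (N) gives $\partial_t\log\langle e^{t\phi(|f|)}\rangle\le t\langle\phi(|f|)^2\rangle$ for $t\ge0$. With (G) and (9), it follows that
$$\langle e^{\phi(f)}\rangle_\infty\le e^{C\|f\|_2^2}.$$
Convergence of the Laplace transforms implies convergence of the finite-dimensional laws and their moments. The limiting characteristic functional is continuous in $L^2$, so Minlos' theorem provides the measure. Translation invariance passes to the limit, as does (2) for $m'<m$. Conversely, if (2) holds for some $m'>0$, then (G) and Lemma 7 give $m'\le m$. ∎

### 3.5 The ground state energy: proof of (d)

Put $\mathsf f=\gamma Q\mu\langle V_\gamma(0)\rangle_\infty$, which is defined because $\gamma<Q$. At fixed $\tau$, the function $Z(\ell,\tau\ell)$ depends only on $\mu\ell^{\gamma Q}$. Girsanov's theorem, translation invariance and the symmetry $\phi\to-\phi$ give
$$\ell\,\frac{d}{d\ell}\log Z(\ell,\tau\ell)=\gamma Q\,\mu\,\partial_\mu\log Z=-2\gamma Q\mu\,\tau\ell^2\langle V_\gamma(0)\rangle_{\ell,\tau\ell}.$$
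Let $0<m'<m$. By (14), uniformly in rational $\tau\ge1$ and large $\ell_1\le\ell_2$,
$$\Big|\big[\log Z(\ell,\tau\ell)+\mathsf f\tau\ell^2\big]_{\ell=\ell_1}^{\ell=\ell_2}\Big|\le C\tau e^{-m'\ell_1}.\tag{15}$$
Divide by $\tau$ and let $\tau\to\infty$. By Lemma 4, there is a constant $y_\infty$ such that
$$y(\ell):=\mathsf f\ell^2-\ell E_0(\ell)=y_\infty+O(e^{-m'\ell}).$$

To identify $y_\infty$, put
$$\Xi(\ell,\ell')=\log Z(\ell,\ell')+\ell'E_0(\ell)=\log\sum_{j\ge0}e^{-\ell'(E_j(\ell)-E_0(\ell))}.$$
For $0<s<\ell'$, the last expression gives
$$\log(1+e^{-\ell'm_\ell})\le\Xi(\ell,\ell')\le e^{\Xi(\ell,s)}e^{-(\ell'-s)m_\ell}.\tag{16}$$
The symmetry (5) gives
$$\Xi(\tau\ell,\ell)-\Xi(\ell,\tau\ell)=\tau y(\ell)-\tau^{-1}y(\tau\ell).\tag{17}$$

By (15) with $\tau=1$, $\Xi(\ell,\ell)$ is bounded as $\ell\to\infty$. So (16) and part (a) give $\Xi(\ell,\tau\ell)=O(e^{-(\tau-1)m'\ell})$ for $\tau>1$.

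By (17), $\Xi(4\ell,\ell)$ is then bounded, and (16) gives $\Xi(4\ell,2\ell)\to0$. Equivalently, $\Xi(2\ell,\ell)\to0$. Now (17) with $\tau=2$ forces $y_\infty=0$. Thus $y(\ell)=O(e^{-m'\ell})$ for every $m'<m$.

Finally take $\tau=3$ and $m'>m/2$. Then (16) and (17) give
$$3y(\ell)\ge\log(1+e^{-\ell m_{3\ell}})-O(e^{-2m'\ell})=e^{-(m+o(1))\ell}.$$
Hence $y(\ell)=e^{-(m+o(1))\ell}$. Since
$$\lambda_0(\mu_R)=\frac1{12}+2\pi\mathsf fR^2-\frac{y(2\pi R)}{2\pi},$$
this proves (d). ∎

## 4. Proof of Theorem 2

We use the coordinate $x=c-L$. Let $T_0=e^{-H^0}$ and $T=e^{-H_\mu}$, and let $T_+=e^{-H^+}$ act in the variable $x$. The operators $T_0$, $T_+$, $T$ are given by (1) at $t=1$ with the respective weights
$$1,\qquad\exp(-e^{\gamma x}M_1^+),\qquad\exp(-e^{\gamma x}M_1^+-e^{-\gamma(x+2L)}M_1^-).$$
Put $W=T_+-T_0$. Let $\mathcal H_s$ be the space with norm $\|u\|_s=\|e^{sx}u\|_{\mathcal H}$. The inner product of $\mathcal H$, linear in the first argument, pairs $\mathcal H_s$ with $\mathcal H_{-s}$. We write $|\cdot|$ for the norm of $\mathcal F$. Constants do not depend on $L$.

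### 4.1 Weighted estimates

**Lemma 8.** *Put $\beta_0=\gamma/20$.*

1. *$W:\mathcal H_s\to\mathcal H_{s'}$ is bounded if $-\beta_0\le s'\le s\le\beta_0$.*
2. *$T_+:\mathcal H_s\to\mathcal H_{s'}$ is bounded if $s'\ge s$, and compact if $s'>s$.*
3. *$\|(T-T_+)u\|_s\le Ce^{-2sL}\|u\|_0$ if $0\le s\le\beta_0$.*

*Proof.* Let $Y\ge0$ be a random variable that does not depend on $x$. For $u,v\in\mathcal H$, put $U(\varphi)=\|u(\cdot,\varphi)\|_{L^2(\mathbb R)}$, and define $V$ from $v$ in the same way. Cauchy–Schwarz in $x$ and Hölder's inequality give
$$\int\mathbb E\big[|u(x,\varphi_0)\,v(x+B_1,\varphi_1)|\,Y\big]dx\le\|Y\|_{L^4}\,(U^{4/3},e^{-\mathbf P}V^{4/3})_{\mathcal F}^{3/4}\le\|Y\|_{L^4}\|u\|_0\|v\|_0 .$$
The last step is Nelson's hypercontractivity: $e^{-\mathbf P}$ is a contraction from $L^{3/2}$ to $L^3$, because $e^2\ge4$.

Multiplying one of our operators by $e^{s'x}$ on the left and $e^{-sx}$ on the right multiplies its weight by $e^{(s'-s)x}e^{-sB_1}$. Use $1-e^{-y}\le y^q$ for $0\le q\le1$, and $e^{-y}\le C_qy^{-q}$ for $q\ge0$. The three bounds follow by taking $Y$ to be, respectively,
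$$e^{-sB_1}(M_1^+)^{(s-s')/\gamma},\qquad Ce^{-sB_1}(M_1^+)^{-(s'-s)/\gamma},\qquad e^{-2sL}(M_1^-)^{s/\gamma}.$$
Each of these is in $L^4$.

If $s'>s$, the operator $A=e^{s'x}T_+e^{-sx}$ remains bounded after multiplication on either side by $e^{\pm(s'-s)x}$. So it is the norm limit of $1_{|x|\le n}A1_{|x|\le n}$. The kernel of the latter is dominated by that of $C_n1_{|x|\le n}T_0$, which is Hilbert–Schmidt since $\operatorname{Tr}e^{-2\mathbf P}<\infty$. Hence $A$ is compact. ∎

The functions in (L2) satisfy
$$\Psi\in\mathcal H_\beta\ \text{ for all }\beta>0,\qquad T_+\Psi=e^{-N-p^2/2}\Psi.\tag{18}$$
To see this, let $\chi$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$, and put $\chi_n=\chi(\cdot+n)$. Then
$$(H^+-N-p^2/2)\chi_n\Psi=-\chi_n'\,\partial_x\Psi-\tfrac12\chi_n''\Psi\longrightarrow0\quad\text{in }\mathcal H_\beta .$$
For $t\le1$ the operators $e^{-tH^+}$ are uniformly bounded on $\mathcal H_\beta$, by comparison with $e^{-tH^0}$. Duhamel's formula gives the equation in (18). Since $\Psi\in\mathcal H_\beta+\mathcal H_0$, Lemma 8(2) then gives $\Psi\in\mathcal H_\beta$.

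### 4.2 One wall

Fix $\lambda_*\ge0$ and put $N_*=\lfloor\lambda_*\rfloor$. For $\lambda$ near $\lambda_*$, write $z=e^{-\lambda}$ and $p_N=\sqrt{2(\lambda-N)}$. This number is imaginary if $\lambda<N$.

A *free wave* is a sum $f=\sum_{N\le N_*}f_N$, where $f_N:\mathbb R\to\mathcal F_N$ solves $-f_N''=p_N^2f_N$. Its *data* are $(f(0),f'(0))$. Call $f$ *admissible* if, for each $N\le N_*$,
$$(1-S_N(p_N))f_N(0)=\frac{1+S_N(p_N)}{ip_N}f_N'(0).\tag{19}$$
For $p_N>0$, this says exactly that $f_N=e^{ip_Nx}v+e^{-ip_Nx}S_N(p_N)v$ for some $v\in\mathcal F_N$.

Since $S_N(0)=-1$, condition (19) is analytic at $p_N=0$. For small $|p_N|$ it determines $f_N(0)$ from $f_N'(0)$, and there is $C_1\ge1$ with
$$|f_N(0)|\le C_1|f_N'(0)|.\tag{20}$$
In all cases the admissible waves form a space of dimension $\sum_{N\le N_*}\dim\mathcal F_N$.

**Proposition 9.** *There are $\beta\in(0,\beta_0]$ and a compact interval $I$, with $\lambda_*$ in its interior, such that the following hold uniformly for $\lambda\in I$. Let $\mathcal K_\lambda$ be the kernel of $T_+-z$ in $\mathcal H_\beta$.*

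1. *For every $u\in\mathcal H_\beta$ there is $\Psi\in\mathcal K_\lambda$ with $\|u-\Psi\|_\beta\le C\|(T_+-z)u\|_\beta$.*
2. *Every $\Psi\in\mathcal K_\lambda$ decomposes as $\Psi=f+r$, with $f$ a free wave and $r\in\mathcal H_{-\beta}$. The data of $f$ and the norm $\|r\|_{-\beta}$ are $O(\|\Psi\|_\beta)$.*
3. *The map $\Psi\mapsto f$ is a bijection onto the admissible waves. The pair $(\Psi,r)\in\mathcal H_\beta\times\mathcal H_{-\beta}$ is obtained from the data of $f$ by a bounded linear map that is Lipschitz in $\lambda$.*

*Proof.* **The free resolvents.** On $\mathcal F_N$, the operator $T_0-z$ is the Fourier multiplier $e^{-k^2/2-N}-z$. It vanishes when $k^2\in p_N^2+4\pi i\mathbb Z$. Choose $\beta$, and then a small complex neighbourhood of $\lambda_*$, so that the only zeros with $|\operatorname{Im}k|\le2\beta$ are $\pm p_N$ for $N\le N_*$, and so that these satisfy $|\operatorname{Im}p_N|\le\beta/2$. Take $I$ inside this neighbourhood, containing no integer except possibly $\lambda_*$. We shrink it below as needed.

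Then $T_0-z$ has inverses $G_\pm$ on $\mathcal H_{\pm\beta}$, analytic in $\lambda$. Let $g\in\mathcal H_\beta\cap\mathcal H_{-\beta}$, and write $\hat g(k)=\int e^{-ikx}g\,dx$. The inverse multiplier equals $-z^{-1}$ plus a function with Gaussian decay in the strip, so we may shift contours:
$$G_+g-G_-g=-\frac1{2\pi}\sum_{N\le N_*}\oint\frac{e^{ikx}\hat g_N(k)}{e^{-k^2/2-N}-z}\,dk.\tag{21}$$
The contour lies in $|\operatorname{Im}k|<\beta$ and encloses the zeros. The right side is a free wave whose data are analytic in $\lambda$. For $p_N>0$, its $N$-th component is
$$\frac i{zp_N}\big(\hat g_N(p_N)e^{ip_Nx}-\hat g_N(-p_N)e^{-ip_Nx}\big).\tag{22}$$

**Part 1.** Let $u\in\mathcal H_{-\beta}$ and $g=(T_+-z)u$. From $(T_0-z)u=g-Wu$ and $zu=T_+u-g$ we get
$$u=G_-(g+z^{-1}Wg)-z^{-1}G_-WT_+u .$$
By Lemma 8, $WT_+$ is compact on $\mathcal H_{-\beta}$, as one sees by factoring through $\mathcal H_0$. So $T_+-z$ has closed range on $\mathcal H_{-\beta}$. It is injective there, because an element of its kernel lies in $\mathcal H_0$ by Lemma 8(2) and vanishes by (L1).

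By duality, $T_+-z$ is onto $\mathcal H_\beta$. A Neumann series gives right inverses $U_\lambda$ that are analytic near $\lambda_*$. Then $P_\lambda=1-U_\lambda(T_+-z)$ is an analytic family of projections onto $\mathcal K_\lambda$. Take $\Psi=P_\lambda u$.

**Part 2.** For $\Psi\in\mathcal K_\lambda$, put $g=-W\Psi$. By Lemma 8(1), $g\in\mathcal H_\beta\cap\mathcal H_{-\beta}$, and $\Psi=G_+g$. Take $r=G_-g$ and use (21).

**Part 3.** If $f=0$, then $\Psi\in\mathcal H_\beta\cap\mathcal H_{-\beta}\subset\mathcal H$, so $\Psi=0$ by (L1). Thus $\Psi\mapsto f$ is injective. The rank of $P_\lambda$ is therefore finite, and hence constant.

Suppose first that $\lambda>N_*$, and write $f_N=e^{ip_Nx}v_N+e^{-ip_Nx}w_N$. The number $(g,\Psi)=-(W\Psi,\Psi)$ is real, and
$$(g,r)=(g,G_-g)=(G_+g,g)=(\Psi,g).$$
So $(g,f)=0$. By (22), this is the flux identity
$$\sum_Np_N\big(|v_N|^2-|w_N|^2\big)=0 .$$
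Consequently the vectors $v_N$ determine $f$, and hence $\Psi$. By (L2) and (18), every choice of the $v_N$ occurs with $w_N=S_N(p_N)v_N$. So the image of $\mathcal K_\lambda$ is exactly the space of admissible waves.

This covers all of $I$ unless $\lambda_*=N_*$. In that case write $\lambda=N_*+p^2/2$. For fixed $u$, condition (19) for the free wave of $P_\lambda u$ is analytic in $p$ and holds for small $p>0$. So it holds for all small complex $p$. Equality of dimensions gives the bijection throughout $I$.

Finally, applying $P_\lambda$ to a basis of $\mathcal K_{\lambda_*}$ gives an analytic basis of $\mathcal K_\lambda$. The matrix of its data is analytic and injective, so it has an analytic left inverse near $\lambda_*$. This proves the last assertion. ∎

When $\lambda_*=N_*$, we shrink $I$ so that (20) holds for $N=N_*$ and $C_1|p_{N_*}|\le\frac1{10}$.

Write $\Psi[f]$ for the solution attached to an admissible wave $f$. It does not depend on the choice of $I$ and $\beta$, since two candidates would differ by an eigenvector of $T_+$ in $\mathcal H$. For a decomposition $\Psi=f+r$, and also for a difference of two such decompositions,
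$$\|\Psi\|_{L^2(x\ge-L)}\le\|\Psi\|_\beta+\|r\|_{-\beta}+\|f\|_{L^2(-L,0)}.\tag{23}$$

### 4.3 Two walls

Cover $[0,E+1]$ by the interiors of finitely many intervals $I$ from Proposition 9. Let $\beta_1$ be the smallest of their exponents, and put
$$\epsilon=e^{-\beta_1L}=\mu^{\beta_1/\gamma}.$$
For each energy we use an interval $I$ that contains it at distance at least $c>0$ from the endpoints, together with the exponent $\beta$ of that interval. Throughout, $L$ is large.

The reflection $\Theta u(x)=\Pi u(-2L-x)$ represents $\phi\mapsto-\phi$, so it commutes with $T$. It satisfies $\|\Theta u\|_\beta=e^{-2\beta L}\|u\|_{-\beta}$. By Cauchy–Schwarz,
$$\Theta u=\pm u\quad\Longrightarrow\quad\|u\|_0\le e^{\beta L}\|u\|_\beta.\tag{24}$$

In the relevant range, each function $2pL+\vartheta_{N,k}(p)$ vanishes at $0$ and has slope $2L+O(1)$. So (3) has $O(L)$ solutions. All of them satisfy $p\ge1/L$, and those on one branch $(N,k)$ are at least $1/L$ apart.

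**Step 1: approximate eigenfunctions.** Let $(N,k,p)$ be the solution of (3) that gives $\Lambda_i$. Put $v=e_{N,k}(p)$ and
$$f_i=e^{ipx}v+e^{-ipx}S_N(p)v .$$
Condition (3) says that $e^{2ipL}\Pi S_N(p)v=\sigma_iv$ with $\sigma_i=\pm1$. Equivalently, $\Theta f_i=\sigma_if_i$. Write $\Psi[f_i]=f_i+r_i$ and define
$$u_i=f_i+r_i+\sigma_i\Theta r_i .$$
Then $\Theta u_i=\sigma_iu_i$. Proposition 9 gives
$$\|u_i-\Psi[f_i]\|_{L^2(x\ge-L)}\le C\epsilon,\qquad\|u_i-1_{[-2L,0]}f_i\|_0\le C.\tag{25}$$
In particular $\|u_i\|_0\le C\sqrt L$. With $z_i=e^{-\Lambda_i}$,
$$(T-z_i)u_i=(T-T_+)u_i+\sigma_i(T_+-z_i)\Theta r_i .$$
By Lemma 8, the right side is $O(\sqrt L\,e^{-2\beta L})$ in $\mathcal H_\beta$. So (24) gives
$$\|(T-z_i)u_i\|_0\le C\sqrt L\,\epsilon.\tag{26}$$

**Step 2: the upper bound.** By (25),
$$(u_i,u_{i'})=\int_{-2L}^0(f_i,f_{i'})_{\mathcal F}\,dx+O(\sqrt L).$$
For a solution of (3),
$$\Big|\int_{-2L}^0e^{2ipx}dx\Big|=\frac{|\sin\vartheta_{N,k}(p)|}p\le C.\tag{27}$$
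Hence $\|u_i\|_0^2=4L+O(\sqrt L)$.

Let $i'\ne i$ correspond to $(N',k',p')$, and suppose that $|\Lambda_i-\Lambda_{i'}|\le L^{-5}$. For each $i$ there are boundedly many such $i'$. If $N\ne N'$, then $f_i$ and $f_{i'}$ are pointwise orthogonal. If $N=N'$, then $|p-p'|\le L^{-4}$, so $k\ne k'$. Replacing $p'$ by $p$ changes $f_{i'}$ by $O(L^{-3})$ on $[-2L,0]$. Orthogonality of $e_{N,k}(p)$ and $e_{N,k'}(p)$, unitarity of $S_N(p)$ and (27) then bound the integral by a constant. In both cases $(u_i,u_{i'})=O(\sqrt L)$.

For all other pairs, (26) and self-adjointness give $(u_i,u_{i'})=O(L^6\epsilon)$. So the Gram matrix of the $u_i$ equals $4L\cdot\mathrm{Id}+O(\sqrt L)$ in operator norm.

Let $\Lambda_j\le E$, and let $P_>$ be the spectral projection of $H_\mu$ onto $(\Lambda_j+\sqrt\epsilon,\infty)$. By (26), $\|P_>u_i\|_0\le C\sqrt{L\epsilon}$ for $i\le j$. Since $j=O(L)$, the operator $1-P_>$ is injective on the $(j+1)$-dimensional span of $u_0,\dots,u_j$. Therefore
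$$\lambda_j\le\Lambda_j+\sqrt\epsilon.\tag{28}$$

**Step 3: there are no other eigenfunctions.** Let $\psi$ be a normalized eigenfunction of $H_\mu$ with eigenvalue $\lambda\le E+\frac12$ and $\Theta\psi=\sigma\psi$. We claim that
$$\operatorname{dist}\Big(\psi,\ \operatorname{span}\{u_i:|\Lambda_i-\lambda|\le C\sqrt\epsilon\}\Big)\le CL^3\sqrt\epsilon.\tag{29}$$

Since $z|\psi|\le T_+|\psi|$, Lemma 8(2) gives $\|\psi\|_\beta\le C$. Lemma 8(3) gives $\|(T_+-z)\psi\|_\beta\le Ce^{-2\beta L}$. By Proposition 9 there is $\Psi[f]=f+r$, with the data of $f$ and $\|r\|_{-\beta}$ bounded, such that
$$\|\psi-\Psi[f]\|_{L^2(x\ge-L-1)}\le C\epsilon .$$
Thus $\psi-f$ is $O(\epsilon)$ in $L^2(|x+L|\le1)$, and so is $f-\sigma\Theta f$. The latter is a free wave with bounded momenta. Its value and derivative at $-L$ are therefore $O(\epsilon)$:
$$(1-\sigma\Pi)f_N(-L)=O(\epsilon),\qquad(1+\sigma\Pi)f_N'(-L)=O(\epsilon).\tag{30}$$
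Each $f_N$ is admissible, so $\Psi[f]=\sum_N\Psi[f_N]$. We treat each $N$ separately, writing $p=p_N$.

*Case A: $p^2\le L^{-2}$.* This includes imaginary $p$, and it can occur only when $N=N_*=\lambda_*$. Put $A=f_N(0)$, $A'=f_N'(0)$, $\mathsf c=\cos pL$ and $\mathsf s=p^{-1}\sin pL$. Then $\mathsf c\ge\cos1$, $\mathsf s>0$, and
$$f_N(-L)=\mathsf cA-\mathsf sA',\qquad f_N'(-L)=p^2\mathsf sA+\mathsf cA' .$$
Both $\mathsf c/\mathsf s$ and $|p|^2\mathsf s/\mathsf c$ are at most $|p|+2/L\le1$. By (30) and (20),
$$2|A'|\le|(1-\sigma\Pi)A'|+|(1+\sigma\Pi)A'|\le C\epsilon/\mathsf c+4C_1(|p|+2/L)|A'| .$$
By our choice of $I$, the last term is at most $|A'|$. So $|A|+|A'|\le C\epsilon/\mathsf c$, and $|f_N|\le CL\epsilon$ on $[-L,0]$. By (23), $\Psi[f_N]$ is $O(L^{3/2}\epsilon)$ in $L^2(x\ge-L)$.

*Case B: $p>1/L$.* Write $f_N=e^{ipx}v+e^{-ipx}S_N(p)v$. Since the data are bounded, $|v|\le CL$. By (30), the coefficient of $e^{ipx}$ in $f_N-\sigma\Theta f_N$ satisfies
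$$\big(1-\sigma e^{2ipL}\Pi S_N(p)\big)v=O(L\epsilon).$$
Expand $v=\sum_kt_ke_{N,k}(p)$. Let $\zeta_k$ be the eigenvalue of $\sigma e^{2ipL}\Pi S_N(p)$ on $e_{N,k}(p)$.

If $|1-\zeta_k|>\sqrt\epsilon$, then $|t_k|\le CL\sqrt\epsilon$. By (23), this term contributes $O(L^{3/2}\sqrt\epsilon)$ to $\Psi[f_N]$ in $L^2(x\ge-L)$.

Suppose instead that $|1-\zeta_k|\le\sqrt\epsilon$. The phase has slope at least $L$, so (3) has a solution $(N,k,p')$ with $|p-p'|\le\sqrt\epsilon$ whose index $i$ satisfies $\sigma_i=\sigma$. Here $p'>0$ because $p>1/L$. Also $|\Lambda_i-\lambda|\le C\sqrt\epsilon$, so $\Lambda_i\in I$. By Proposition 9(3) and (23), this term contributes $t_k\Psi[f_i]+O(L^{5/2}\sqrt\epsilon)$ in $L^2(x\ge-L)$.

Now sum over the boundedly many pairs $(N,k)$ and use (25). On $\{x\ge-L\}$, the function $\psi$ is within $CL^3\sqrt\epsilon$ of a combination of functions $u_i$ with parity $\sigma$ and $|\Lambda_i-\lambda|\le C\sqrt\epsilon$. Applying $\Theta$ gives the same bound on $\{x\le-L\}$. This proves (29).

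**Step 4: the lower bound.** Let $\Lambda_j\le E$. By (28), $\lambda_j\le E+\frac12$. Choose orthonormal eigenfunctions $\psi_0,\dots,\psi_j$, each of definite parity. By (29), each lies within $CL^3\sqrt\epsilon$ of
$$\operatorname{span}\{u_i:\Lambda_i\le\lambda_j+C\sqrt\epsilon\}.$$
Since $j=O(L)$, this span has dimension at least $j+1$. Hence $\Lambda_j\le\lambda_j+C\sqrt\epsilon$. Together with (28), this proves Theorem 2 with $\delta=\beta_1/(2\gamma)$. ∎
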